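# Cancellation and unique factorization of homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite complexes cancel from products up to homotopy, and which simply connected finite complexes cancel from wedges. In particular, every connected finite complex with nonzero Euler characteristic cancels from products and factors uniquely into indecomposables. We also prove unique factorization for p-localizations of nilpotent finite complexes with no H-space hypothesis, and for rational homotopy types with no weight hypothesis. The method adapts Sakurai's proof of unique tensor factorization for local algebras.

## 1. Introduction

Spaces are connected, pointed and of CW type, and homotopic maps are identified. **In statements about wedges, all spaces are simply connected.**

A space $Z$ *cancels from products* if $X\times Z\simeq Y\times Z$ implies $X\simeq Y$ for all spaces $X,Y$. It is *indecomposable* if it is neither contractible nor a product of two non-contractible spaces. The same terms are used for wedges. Uniqueness of a decomposition means uniqueness of the factors up to order and homotopy equivalence.

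### Previous results

Cancellation fails in general. Charlap [Ch] showed this for products with $S^1$, and Freyd [Fr] for wedges in the stable range. Hilton and Roitberg [HR] found a manifold $N\not\simeq Sp(2)$ with $N\times S^3\cong Sp(2)\times S^3$. These examples raise two questions: which spaces cancel, and does localization restore unique factorization? The best results I know are the following.

* Wilkerson [Wi] proved unique product factorization for p-local H-spaces that are finite or have finitely many nonzero homotopy groups. He also proved unique wedge decomposition for finite p-local co-H-spaces. Gray [Gr], Franetič–Pavešić [FP] and Huang–Wu [HW] treated spaces of finite type, still assuming an H- or co-H-structure.
* Body and Douglas proved unique product factorization for simply connected rational homotopy types that are formal [BD1] or have positive weights [BD2], under finiteness conditions. Douglas and Renner [DR] treated products and coproducts, again assuming positive weights.
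* Bokor [Bo] proved an integral wedge cancellation theorem for complexes $S^{2n}\cup e^{4n}$ with attaching map of infinite order. For complexes of finite type, Kozma [Ko] showed that $X\vee Z\simeq Y\vee Z$ implies $\pi_*X\cong\pi_*Y$.

Llerena [Ll] observed that all known examples of non-cancellation have $X$ and $Y$ in the same *genus*, meaning that $X_{(p)}\simeq Y_{(p)}$ for every prime $p$.

### New results

The Gottlieb group $G_n(Z)$ consists of those $\sigma\in\pi_nZ$ for which $(\sigma,1):S^n\vee Z\to Z$ extends over $S^n\times Z$.

**Theorem A.** *For a finite complex $Z$, with any fundamental group, the following are equivalent.*

* (a) *$Z$ cancels from products.*
* (b) *$X\times Z\simeq Y\times Z$ implies $X\simeq Y$ for finite complexes $X,Y$.*
* (c) *The Hurewicz map $G_n(Z)\to H_n(Z;\mathbb Q)$ is zero for all $n\ge1$.*

*If they hold, $Z$ is uniquely a finite product of indecomposables. They hold whenever $\chi(Z)\ne0$. For simply connected $Z$, they hold if and only if no odd-dimensional rational sphere is a factor of $Z_{\mathbb Q}$.*

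**Theorem B.** *For a simply connected finite complex $Z$, the following are equivalent.*

* (a) *$Z$ cancels from wedges.*
* (b) *$X\vee Z\simeq Y\vee Z$ implies $X\simeq Y$ for finite complexes $X,Y$.*
* (c) *No rational sphere is a wedge summand of $Z_{\mathbb Q}$.*

*If they hold, $Z$ is uniquely a finite wedge of indecomposables.*

**Theorem C.** *Let $p$ be a prime.*

1. *Let $Z$ be nilpotent, and either a finite complex or of finite type with finitely many nonzero homotopy groups. Then $Z_{(p)}$ cancels from products and is uniquely a finite product of indecomposables.*
2. *Let $Z$ be a simply connected finite complex. Then $Z_{(p)}$ cancels from wedges and is uniquely a finite wedge of indecomposables.*

**Theorem D.** *Every nilpotent rational space of finite type is uniquely a product of at most countably many indecomposables. Every simply connected one is uniquely a wedge of at most countably many indecomposables. In both cases the indecomposables cancel.*

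**Corollary E.** *Let $X,Y,Z$ be nilpotent finite complexes. If $X\times Z\simeq Y\times Z$, or if $X^k\simeq Y^k$ for some $k\geq1$, then $X$ and $Y$ have the same genus. The same holds for wedges of simply connected finite complexes.*

We do not treat the infinite p-local or p-complete decompositions of [Gr, FP, HW].

### Method

Sakurai [Sa] attaches to a retract $Q$ of a tensor product of local algebras two endomorphisms $\beta,\gamma$ whose linearizations add up to the identity. He shows that Fitting's decomposition for $\beta$ factors $Q$, although endomorphisms of $Q$ cannot be added. So $\beta$ or $\gamma$ is invertible when $Q$ is indecomposable. Section 3 carries this idea over to spaces, using telescopes as in [Wi], and Theorem D follows.

Over $\mathbb Z$ and $\mathbb Z_{(p)}$, Fitting's lemma fails. We control the failure by showing that the linearization of $\beta\gamma$ comes from an action or coaction on $Q$ (Lemma 5.1). This is a homotopical version of the classical fact that the corresponding endomorphism of a group has central image.

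Standard facts on localization are taken from [HMR].

## 2. Strongly prime spaces

We treat products and wedges together. Write $\square$ for $\times$ or $\vee$, and say "factor" in both cases. Define a functor $T=(T_n)_{n\ge1}$ to graded abelian groups as follows.

* In the product case, $T_1=H_1(-;\mathbb Z)$ and $T_n=\pi_n$ for $n\ge2$.
* In the wedge case, $T_n=H_n(-;\mathbb Z)$.

Then $T(B\,\square\, C)=TB\oplus TC$. Write $i_B$ and $\rho_B$ for the inclusion and projection of a factor, and put $e_B=i_B\rho_B$.

An *operation* on $Q$ is a map $Q\times Q\to Q$, respectively $Q\to Q\vee Q$. Its *components* are its composites with the two inclusions, respectively projections. It is *balanced* if its composite with the diagonal, respectively the fold map, is the identity. The components $\beta,\gamma$ of a balanced operation satisfy
$$T\beta+T\gamma=1 .$$

A *double decomposition* is a space with two decompositions $W\simeq Q\,\square\, R\simeq B\,\square\, C$. It gives a balanced operation
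$$Q\times Q\to B\times C\simeq W\to Q,\qquad\text{respectively}\qquad Q\to W\simeq B\vee C\to Q\vee Q,$$
with components
$$\beta=\rho_Qe_Bi_Q,\qquad \gamma=\rho_Qe_Ci_Q. \tag{1}$$
Call $Q$ *strongly prime* if it is indecomposable and, for every double decomposition, $\beta$ or $\gamma$ is an equivalence. No finiteness is assumed of $R,B,C$.

**Lemma 2.1.** *Let $Q$ be strongly prime and $Q\,\square\, R\simeq P_1\square\cdots\square P_N$. Then there are an index $i$ and a space $P'$ with*
$$P_i\simeq Q\,\square\, P',\qquad R\simeq P_1\square\cdots\square P_{i-1}\,\square\, P'\,\square\, P_{i+1}\square\cdots\square P_N .$$

*Proof.* By induction it suffices to treat two factors $B,C$, and we may assume that $\beta$ is an equivalence. Put $s=\rho_Bi_Q$ and $r=\rho_Qi_B$, so that $\beta=rs$.

For products, let $B'$ be the homotopy fibre of $r$. The map $(r\rho_B,\rho_R):W\to Q\times R$ lies over $R$ and is $\beta$ on the fibre, so it is an equivalence. Hence $\rho_R$ maps the homotopy fibre $B'\times C$ of $r\rho_B$ to $R$ by an equivalence. The composite
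$$B\to W\to R\simeq B'\times C\to B'$$
restricts to the identity of $B'$. Together with $r$, it gives $B\simeq Q\times B'$.

For wedges, let $B'$ be the cofibre of $s$. The map $(i_Bs,i_R):Q\vee R\to W$ is a homology isomorphism, so $R\to W\to B'\vee C$ is an equivalence. The composite
$$B'\to B'\vee C\simeq R\to W\to B$$
is a section of $B\to B'$. Together with $s$, it gives $Q\vee B'\simeq B$. ∎

**Corollary 2.2.** *Let $Z\simeq Q_1\square\cdots\square Q_m$ with each $Q_i$ strongly prime. Then $Z$ cancels, and its decomposition into indecomposables is unique. If the $k$-th $\square$-powers of $Z$ and $Y$ are equivalent, then $Z\simeq Y$.*

*Proof.* Apply Lemma 2.1 to $Q_i\,\square\, X\simeq Q_i\,\square\, Y$. In one case $Q_i\simeq Q_i\,\square\, P'$ and $X\simeq P'\,\square\, Y$, and $P'$ must be contractible. In the other, $Y\simeq Q_i\,\square\, P'\simeq X$. So each $Q_i$ cancels, and hence so does $Z$.

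Given any decomposition $Z\simeq P_1\square\cdots\square P_N$, remove the $Q_i$ one at a time using Lemma 2.1. This partitions the $Q_i$ into $N$ families whose $\square$-products are $P_1,\dots,P_N$. The other two assertions follow. ∎

## 3. The splitting lemma

Call an endomorphism $f$ of a group $G$ *Fitting* if the chains $\ker f^k$ and $\operatorname{im}f^k$ stabilize, say at $K$ and $I$. Then $G=K\rtimes I$, and $f$ is nilpotent on $K$ and bijective on $I$. Both the limit and the colimit of the iterates of $f$ are identified with $I$. We use three elementary facts.

**(F1)** If $f$ is Fitting on an invariant normal subgroup and on the quotient, then it is Fitting. Indeed, if those chains stabilize at step $k$, the chains on $G$ stabilize at step $2k$.

**(F2)** If $G$ is abelian and some $(f-f^2)^kG$ is finite, then $f$ is Fitting. Apply the Chinese remainder theorem to the quotient by this subgroup, and then use (F1).

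**(F3)** If $G$ and $\operatorname{colim}(G,f)$ are finitely generated modules over a subring $\Lambda\subseteq\mathbb Q$, then $f$ is Fitting. Here the kernels stabilize at some $K$, and the colimit is an ascending union of copies of $G/K$. The union stabilizes, so $f$ is bijective on $G/K$.

**Lemma 3.1.** *Let $f:Q\to Q$ be Fitting on every homotopy group. Then there are maps $s:X\to Q$ and $r:Q\to X$ with $rs=1$ such that $\operatorname{im}s_*=I$ and $\ker r_*=K$ on each homotopy group. If $f$ is Fitting on homology, the same holds there.*

*Proof.* Let $r:Q\to X$ be the inclusion into the telescope of $f$. Let $s$ be the projection to $Q$ from a CW model of the base component of the homotopy limit of $\cdots\xrightarrow{f}Q\xrightarrow{f}Q$.

The towers of homotopy groups are Mittag-Leffler, so the homotopy groups of the limit are the groups $I$ [BK, IX.3.1]. Thus $rs$ is an equivalence, which we use to identify the source of $s$ with $X$.

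On homology, $r_*$ is the map to the colimit, so its kernel is $K$. Also $\operatorname{im}s_*\subseteq I$, because $s$ factors through every $f^k$. Since $r_*s_*=1$, equality holds. ∎

**Lemma 3.2.** *Let $Q$ be indecomposable, with a balanced operation $\mu$ whose components are $\beta,\gamma$. Suppose that every $T_n\beta$ is Fitting. In the wedge case, suppose also that the $T_nQ$ are finitely generated modules over a subring $\Lambda\subseteq\mathbb Q$. Then either $\beta$ is an equivalence, or every $T_n\beta$ is nilpotent and $\gamma$ is an equivalence.*

*Proof.* *Products.* On $G=\pi_1Q$, the images of $\beta$ and $\gamma$ commute, and $x=\beta(x)\gamma(x)$. Applying $\beta$ to this identity, and also substituting $\beta(x)$ for $x$, gives $\beta\gamma=\gamma\beta$. The image of $\beta\gamma$ therefore lies in the abelian group $\beta(G)\cap\gamma(G)$, so $\beta\gamma$ kills $[G,G]$. Consequently
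$$\beta\text{ and }\gamma\text{ are idempotent on }[G,G]. \tag{2}$$
By (F1), $\beta$ is Fitting on $G$, and hence on all homotopy groups.

Take $X,r,s$ from Lemma 3.1 for $\beta$, and let $Y$ be the homotopy fibre of $r$. On each homotopy group, the composite $X\times Y\to Q\times Q\xrightarrow{\mu}Q$ induces
$$I\times K\to\pi_nQ,\qquad (x,y)\mapsto\beta(x)\gamma(y).$$
Now $\beta$ is bijective on $I$. The map $\gamma(y)=\beta(y)^{-1}y$ is bijective on $K$, since it induces the identity on each $\ker\beta^{j+1}/\ker\beta^j$. So $X\times Y\simeq Q$.

*Wedges.* The homology groups of the telescope of $\beta$ are finitely generated over $\Lambda$, and hence so are its homotopy groups. By (F3), Lemma 3.1 applies. Let $Y$ be the cofibre of $s$. The composite $Q\xrightarrow{\mu}Q\vee Q\to X\vee Y$ induces $\beta|_I\oplus(1-\beta)|_K$ on homology, so it is an equivalence.

In both cases $Y$ or $X$ is contractible. These are the two alternatives of the lemma. ∎

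## 4. Proof of Theorem D

Endomorphisms of finite-dimensional vector spaces are Fitting. By Lemma 3.2, every indecomposable among the spaces of Theorem D is strongly prime, and so it cancels.

*Uniqueness.* In a countable decomposition of a space $Z$ of finite type, the connectivities of the factors tend to infinity. Fix an indecomposable $Q$ as above. Collect all but finitely many factors into one that is more highly connected than $Q$. Repeated use of Lemma 2.1 shows that the number of factors equivalent to $Q$ is the largest $m$ for which the $m$-th $\square$-power of $Q$ is a factor of $Z$. This number depends only on $Z$.

*Existence.* Consider any chain with $F_0=Z$ and $F_{k-1}\simeq C_k\,\square\, F_k$. By finite type, the connectivity of $C_k$ tends to infinity. Let $F$ be the telescope of the projections in the product case, and the homotopy limit of the inclusions in the wedge case. Checking on homotopy groups, respectively homology, gives
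$$F_k\simeq F\,\square\, C_{k+1}\,\square\, C_{k+2}\,\square\cdots\qquad(k\geq0).$$

Suppose $T_nZ\ne0$. Choose $F_k$, among the factors of $F_{k-1}$ with $T_nF_k\ne0$, to minimize $\sum_{j\le k}\dim T_jF_k$. Then $T_nF\neq0$. If $F\simeq F'\,\square\, F''$ with $T_nF'\ne0$ and $T_kF''\ne0$, then $F'$ contradicts the choice of $F_k$. So $F$ is an indecomposable factor of $Z$ with $T_nF\neq0$.

Now form a new chain by repeatedly splitting off such a factor, always in the lowest nonzero degree. The limit of this chain has $T=0$, so it is contractible. The displayed formula with $k=0$ is the required decomposition. ∎

## 5. Integral cancellation

Fix a double decomposition, with $\beta,\gamma$ as in (1).

**Lemma 5.1.** *There is an operation $\psi$ on $Q$ with components $(1,\delta)$ such that $T\delta=T\beta-(T\beta)^2$.*

*Proof.* For products, consider
$$Q\times R\simeq W\xrightarrow{(\rho_Be_Q,\ \rho_C)}B\times C\simeq W\xrightarrow{\rho_Q}Q.$$
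It restricts to the identity on $Q$ and to $\rho_Qe_Ci_R$ on $R$. Precompose it with $1\times\rho_Re_Ci_Q$.

For wedges, consider
$$Q\xrightarrow{i_Q}W\simeq B\vee C\xrightarrow{(e_Qi_B,\ i_C)}W\simeq Q\vee R.$$
Its projections are the identity and $\rho_Re_Ci_Q$. Follow it by $1\vee\rho_Qe_Ci_R$.

In both cases $\delta=\rho_Qe_Ce_Re_Ci_Q$. Since $Te_R=1-Te_Q$, we get $T\delta=T\gamma-(T\gamma)^2=T\beta-(T\beta)^2$. ∎

In the product case, let $E$ be a CW model of the identity component of the monoid of unbased self-maps of $Q$. Let $\omega:E\to Q$ be evaluation at the base point, so that $\omega_*\pi_nE=G_n(Q)$. The adjoint of $\psi$ is a map
$$\tilde\delta:Q\to E\qquad\text{with}\qquad\omega\tilde\delta=\delta.$$
The rational Hurewicz map of a connected associative H-space is injective [MM, Appendix]. This applies to $E$, and it also shows that $E_{\mathbb Q}$ is a product of Eilenberg–Mac Lane spaces.

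In the wedge case we use the following lemma instead.

**Lemma 5.2.** *Suppose that $H_*(Q;\mathbb Q)$ is finite-dimensional. Let $s:X\to Q_{\mathbb Q}$ and $r:Q_{\mathbb Q}\to X$ be given by Lemma 3.1 for $\delta_{\mathbb Q}$. Then $X$ is a finite wedge of rational spheres and is a wedge summand of $Q_{\mathbb Q}$.*

*Proof.* The components $1$ and $r\delta_{\mathbb Q} s$ of $(r\vee r)\psi_{\mathbb Q}s$ are equivalences, so $X$ is a co-H-space. A simply connected rational co-H-space is a wedge of rational spheres [Be, He]. If $Y$ is the cofibre of $s$, then $\psi_{\mathbb Q}$ followed by $Q_{\mathbb Q}\vee Q_{\mathbb Q}\to Y\vee X$ is a homology isomorphism. ∎

**Proof that B(c) implies B(a) and unique decomposition.** Since $\tilde H_*(Z)$ is finitely generated, $Z$ is a finite wedge of indecomposables. Let $Q$ be one of them, and take any double decomposition.

By (c) and Lemma 5.2, $\delta$ is nilpotent on reduced rational homology. So a power of $T\delta$ has finite image. By Lemma 5.1 and (F2), $T\beta$ is Fitting. Lemma 3.2 shows that $Q$ is strongly prime, and Corollary 2.2 applies. ∎

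**Proof that A(c) implies A(a) and unique decomposition.** We first bound the number of non-contractible factors $Z_i$ in a product decomposition of $Z$. The group $\bigoplus\tilde H_*(Z_i)$ is a summand of $\tilde H_*(Z)$, which bounds the number of factors that are not acyclic.

If $Z_i$ is acyclic, then $\pi=\pi_1Z_i$ is finitely generated, perfect and nontrivial. Groups of odd order are solvable [FT], so $\pi$ is infinite or of even order. The trivial $\mathbb F_2\pi$-module $\mathbb F_2$ is therefore not projective. Being finitely presented, it is not flat. Hence $H_1(Z_i;M_i)\ne0$ for some local system $M_i$ of $\mathbb F_2$-vector spaces. By the Künneth theorem, there are at most $\dim Z$ such factors.

Thus $Z$ is a finite product of indecomposables. Let $Q$ be one of them. It inherits (c), because its Gottlieb groups and its homology inject into those of $Z$. Take any double decomposition.

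For $x\in\pi_nE$, the class $\omega_*x$ has zero rational Hurewicz image. So does $\tilde\delta_*\omega_*x\in\pi_nE$, which is therefore torsion. Since $\delta^2=\omega\tilde\delta\omega\tilde\delta$, the group $\delta^2_*(\pi_nQ)$ is abelian and torsion for every $n\ge1$.

In particular, $\delta^2\rho_Q:Z\to Q$ has finite image on $\pi_1$, and its kernel there is finitely generated. So this map extends over a finite complex $Z'$ with finite fundamental group, obtained from $Z$ by attaching 2-cells. By Serre's theorem, applied to the universal cover, each $\pi_nZ'$ is finitely generated. Hence each $\delta^2_*(\pi_nQ)$ is finitely generated, and so finite.

Now Lemma 5.1, (F2) and Lemma 3.2 show that $Q$ is strongly prime. Corollary 2.2 applies. ∎

The remaining assertions about condition A(c) are essentially known [Go, Op]. We include the short proof.

**Lemma 5.3.** *Let $Z$ be a finite complex. If $\sigma\in G_n(Z)$ has nonzero rational Hurewicz image, then $n$ is odd and $\chi(Z)=0$. For simply connected $Z$, such a $\sigma$ exists if and only if $n$ is odd and $S^n_{\mathbb Q}$ is a factor of $Z_{\mathbb Q}$.*

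*Proof.* Let $A:S^n\times Z\to Z$ extend $(\sigma,1)$, and write $A^*x=1\times x+[S^n]\times\partial x$. Then $\partial$ is a derivation of $H^*(Z;\mathbb Q)$ of degree $-n$, and $\partial v=1$ for some $v\in H^n(Z;\mathbb Q)$.

If $n$ is even, then $\partial(v^k)=kv^{k-1}$. So no power of $v$ vanishes, which is impossible. If $n$ is odd, then $v^2=0$ and $\partial(vx)+v\,\partial x=x$. So multiplication by $v$ is an exact differential of odd degree, and $\chi(Z)=0$.

Let $Z$ be simply connected, and let $F$ be the homotopy fibre of $v:Z_{\mathbb Q}\to K(\mathbb Q,n)=S^n_{\mathbb Q}$. Then $A$ gives a map $S^n_{\mathbb Q}\times F\to Z_{\mathbb Q}$ that is bijective on homotopy groups. Conversely, a factor $K(\mathbb Q,n)$ gives an element of $G_n(Z_{\mathbb Q})$ with nonzero Hurewicz image, and $G_n(Z_{\mathbb Q})=G_n(Z)\otimes\mathbb Q$ for simply connected finite $Z$ [La]. ∎

## 6. The p-local theorem

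Let $Z$ be as in Theorem C. The number of non-contractible factors in a decomposition of $Z_{(p)}$ is bounded by the number of generators of its total homology or of $TZ_{(p)}$. By Corollary 2.2, it suffices to show that an indecomposable factor $Q$ is strongly prime.

Fix a double decomposition and put $b=T\beta$. We shall replace $b$ by a Fitting endomorphism that is congruent modulo $p$ to a power of $b$. Endomorphisms of graded modules are always of degree zero.

### 6.1 Modifying an operation

Let $\mathcal G\subseteq\operatorname{End}(TQ)$ consist of all $T\eta$ such that some operation on $Q$ has components $(1,\eta)$.

**Lemma 6.1.** *The set $\mathcal G$ is an additive group containing $b^m-b$ for all $m\geq1$. For each $c\in\mathcal G$, some balanced operation has components inducing $b+c$ and $1-b-c$.*

*Proof.* We write the product case using variables. Let $\varphi,\varphi'$ have components $(1,\eta)$ and $(1,\eta')$. Then $\varphi'(\varphi(x,y),y)$ realizes $T\eta+T\eta'$.

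The shear map $(x,y)\mapsto(\varphi(x,y),y)$ is an equivalence. Its inverse has the form $(\bar\varphi(x,y),y)$, and $\bar\varphi$ realizes $-T\eta$.

The operation $\psi(x,\beta^jy)$ realizes $(b-b^2)b^j$. Summing over $0\le j\le m-2$ gives $b-b^m\in\mathcal G$.

Finally, let $\mu$ be the balanced operation of the double decomposition, and let $c=T\eta$. Then
$$\mu'(x,y)=\varphi\big(\bar\varphi(\mu(x,y),y),x\big)$$
is balanced and has the required components.

These constructions use only composites, products, diagonals and the inverse of the shear map. Reversing all arrows gives the wedge case, in which the shear map is a homology isomorphism. ∎

### 6.2 Realizing rational endomorphisms

We use the following compactness property. A map from $Q$ to the telescope of a sequence of simple p-local spaces factors through a finite stage, provided that $Z$ is finite or that the homotopy groups of these spaces vanish above a fixed degree. Indeed, $Q$ is a retract of $Z_{(p)}$. Maps from $Z_{(p)}$ to such spaces correspond to maps from $Z$, and in the second case to maps from a fixed finite skeleton of $Z$.

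The integral case of the next lemma will be needed in Section 7.

**Lemma 6.2.** *Let $P$ be a simply connected finite complex and $S$ a finite wedge of spheres of dimension at least 2. Alternatively, let $P$ be a retract of the p-localization of such a complex, and let the spheres be p-local. If $P_{\mathbb Q}\to P_{\mathbb Q}\vee S_{\mathbb Q}$ has projections $(1,\lambda_0)$, then some map $P\to P\vee S$ has projections $(1,\lambda)$, where $\lambda$ is a nonzero multiple of $\lambda_0$ on reduced rational homology.*

*Proof.* The homotopy fibre of a projection $P\vee A\to P$ is naturally $A\wedge(\Omega P)_+$. For $A=S_{\mathbb Q}$, this fibre is unchanged when $P$ is rationalized. Hence $P\vee S_{\mathbb Q}$ is the homotopy pullback of
$$P\to P_{\mathbb Q}\leftarrow P_{\mathbb Q}\vee S_{\mathbb Q}.$$
The given map therefore lifts to a map $P\to P\vee S_{\mathbb Q}$ whose first projection is the identity.

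The target is the telescope of the self-maps $1\vee k$ of $P\vee S$, for $k=2,3,\dots$, where $k$ has degree $k$ on each sphere. By compactness, the lift factors through a finite stage. ∎

Put $V=TQ\otimes\mathbb Q$. Write $V=V'\oplus V''$, where $\delta$ is bijective on $V'$ and nilpotent in each degree of $V''$. Extend endomorphisms of $V'$ by zero on $V''$.

**Lemma 6.3.** *The space $V'$ has finite total dimension. Moreover, $\mathcal G$ contains a $\mathbb Z_{(p)}$-submodule $\mathcal M$ whose image in $\operatorname{End}(V)$ has rational span $\operatorname{End}(V')$.*

*Proof.* *Products.* The map $\tilde\delta_*$ is injective on $V'$, and the rational Hurewicz map of $E$ is injective. So $V'$ embeds in $H_*(Q;\mathbb Q)$ as well as in $V$. One of these is finite-dimensional.

The space $E$ is p-local. To see this, note that $\Omega E$ is weakly equivalent to the space of sections of the free loop fibration of $Q$. For $k$ prime to $p$, the $k$-th power map is a fibrewise equivalence of this fibration, since $Q$ is nilpotent and p-local.

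It follows that the $k$-th power map of $E$ is an equivalence for $k$ prime to $p$. Thus $\mathcal G=\{T(\omega f):f\in[Q,E]\}$ is a $\mathbb Z_{(p)}$-module.

Let $u\in\operatorname{End}(V')$. Since $E_{\mathbb Q}$ is a product of Eilenberg–Mac Lane spaces, it has a self-map $a$ inducing $\tilde\delta_*u\,\omega_*$ on homotopy groups. Also $E_{\mathbb Q}$ is the telescope of the $p$-th power map of $E$. If the homotopy groups of $Q$ vanish above some degree, so do those of $E$. So under either hypothesis on $Z$, compactness applies to
$$Q\xrightarrow{\tilde\delta}E\to E_{\mathbb Q}\xrightarrow{a}E_{\mathbb Q}.$$
It gives $f:Q\to E$ such that $\omega f$ induces $p^j\delta_*u\,\delta_*$ on $V$ for some $j$. The map $u\mapsto\delta_*u\,\delta_*$ is a bijection of $\operatorname{End}(V')$. Let $\mathcal M$ be the $\mathbb Z_{(p)}$-span of the resulting elements $T(\omega f)$.

*Wedges.* Here $V$ itself is finite-dimensional. Take $X,r,s$ from Lemma 5.2, and write $X=S_{\mathbb Q}$ for a finite wedge $S$ of p-local spheres. Taking a multiple of $s$ on each sphere gives a map $j:S\to Q$ that maps $TS\otimes\mathbb Q$ isomorphically onto $V'$.

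Apply Lemma 6.2 to $(1\vee r)\psi_{\mathbb Q}$. This gives $\theta:Q\to Q\vee S$ with projections $(1,\lambda)$, where $\lambda_*$ kills $V''$ and maps $V'$ isomorphically onto $TS\otimes\mathbb Q$.

Every endomorphism of $TS$ is induced by a self-map $u$ of $S$, and $(1\vee ju)\theta$ has components $(1,ju\lambda)$. Take $\mathcal M=Tj\circ\operatorname{End}(TS)\circ T\lambda$. ∎

### 6.3 Proof of Theorem C and Corollary E

Let $L$ be the image of $TQ$ in $V$, and put $L'=L\cap V'$. This is a $b$-invariant graded lattice of finite rank in $V'$. By Lemma 6.3, there is $N\geq1$ such that every element of $p^N\operatorname{End}(L')$ is induced by an element of $p\mathcal M$.

Apply Fitting's lemma to the finite module $L'/p^NL'$. For some $m\geq1$, the map $b^m$ on this module is the direct sum of an automorphism and a zero map. Both summands are free over $\mathbb Z/p^N$. Lifting homogeneous bases and matrices gives $u\in\operatorname{End}(L')$ with $u\equiv b^m\pmod{p^N}$, such that $u$ is the direct sum of an automorphism and a zero map.

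Choose $c\in p\mathcal M$ inducing $u-b^m$ on $V'$ and zero on $V''$. Put
$$b'=b^m+c .$$
On $V'$ we have $b'=u$. On $V''$ we have $b'=b^m$, whose eigenvalues lie in $\{0,1\}$ by Lemma 5.1.

So in each degree the characteristic polynomial of $b'$ on $L$ is $x^kg(x)$, with $g(0)$ a unit of $\mathbb Z_{(p)}$. These two factors are comaximal, so $b'$ is Fitting in each degree of $L$. The torsion subgroup of $T_nQ$ is finite, so $b'$ is Fitting on $T_nQ$ by (F1).

By Lemma 6.1, $b'$ is induced by the first component of a balanced operation. By Lemma 3.2, it is either bijective in every degree or nilpotent in every degree. Since $b'\equiv b^m\pmod p$, Nakayama's lemma shows that $T\beta=b$ is bijective in the first case, and that $T\gamma=1-b$ is bijective in the second.

For wedges, the corresponding map $\beta$ or $\gamma$ is then an equivalence. For products, it remains to check $G=\pi_1Q$. The map is surjective on the abelianization of the nilpotent group $G$, hence on $G$, and hence on $[G,G]$. By (2) it is the identity on $[G,G]$. It is therefore bijective on $G$.

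Thus $Q$ is strongly prime, which proves Theorem C. Corollary E follows by localizing at each prime and applying Corollary 2.2. ∎

## 7. Failure of cancellation

It remains to prove (b) ⇒ (c) in Theorems A and B. As in the classical examples, we realize elementary matrices by self-equivalences of $Z\,\square\, Z$. We then distinguish two spaces by a determinant modulo a large prime $\ell$.

Put $D=\dim Z$. We use the following facts for an odd prime $\ell$ [To].

* The $\ell$-primary part of the stable stem $\pi_i^s$ vanishes for $0<i<4\ell-5$, except that it is $\mathbb Z/\ell$ for $i=2\ell-3$.
* A generator $\alpha_1$ of that group is detected by $\mathcal P^1$ and desuspends to an element of order $\ell$ on $S^3$.

### 7.1 Products

Suppose that A(c) fails. Choose $\sigma\in G_n(Z)$ and $A:S^n\times Z\to Z$ as in Lemma 5.3, so that $n$ is odd. Choose a basis $v_1,\dots,v_t$ of $H^n(Z;\mathbb Z)/\text{torsion}$ with
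$$d=\langle v_1,\sigma\rangle\ne0,\qquad\langle v_i,\sigma\rangle=0\quad(i>1).$$
Since $K(\mathbb Q,n)$ is a telescope of self-maps of $S^n$, there is a map $g:Z\to S^n$ with $g^*[S^n]=Nv_1$ modulo torsion, for some $N\neq0$.

Choose a prime $\ell\ge5$ such that $\ell\nmid dN$, the group $H^*(Z;\mathbb Z)$ has no $\ell$-torsion, and $q:=2\ell-2>2D$.

*A self-equivalence.* Write $v_i',v_i''\in H^n(Z\times Z;\mathbb F_\ell)$ for the classes pulled back from the two factors. The equivalence $(x,y)\mapsto(A(g(y),x),y)$ sends $v_1'$ to $v_1'+dNv_1''$ and fixes the other listed classes. Together with its conjugate by the interchange map, it generates the action of $SL_2(\mathbb F_\ell)$ on the span of $v_1',v_1''$. So some self-equivalence $\Phi$ of $Z\times Z$ satisfies
$$\Phi^*v_1'=2v_1',\qquad\Phi^*v_i'=v_i'\quad(i>1). \tag{3}$$

*The examples.* The classifying space $BSG$ of stable oriented spherical fibrations is simply connected, with finite homotopy groups $\pi_iBSG=\pi^s_{i-1}$ for $i\geq2$. So $BSG_{(\ell)}$ is a factor of it. Define the Wu class $w\in H^q(BSG;\mathbb F_\ell)$ by $\mathcal P^1U=wU$, where $U$ is the Thom class. By the facts above, $w:BSG_{(\ell)}\to K(\mathbb F_\ell,q)$ is $2q$-connected. Hence
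$$[Y,BSG_{(\ell)}]\cong H^q(Y;\mathbb F_\ell)\qquad\text{when }\dim Y<2q. \tag{4}$$

Let $P$ be a wedge of $t$ copies of $S^{q-n}$, with cohomology basis $x_1,\dots,x_t$. For $a=1,2$ put
$$w_a=a\,v_1x_1+v_2x_2+\dots+v_tx_t\in H^q(Z\times P;\mathbb F_\ell).$$
Fix $M>2q$. By (4), $w_a$ determines an oriented $S^M$-fibration over $Z\times P$ with Wu class $w_a$. Its total space $X_a$ has the homotopy type of a finite complex, and is simply connected if $Z$ is.

The complex $Z\times Z\times P$ has dimension less than $2q$. By (3) and (4), the pullbacks of the two fibrations to this complex correspond under $\Phi\times1$. Hence
$$X_1\times Z\simeq X_2\times Z.$$

*They are distinct.* By the Gysin sequence, $X_a$ has the cohomology of $Z\times P$ below degree $M$, and $H^M(X_a;\mathbb Z)\cong\mathbb Z$. A generator $u_a$ satisfies $\mathcal P^1u_a=w_au_a$, and multiplication by $u_a$ is injective on $H^q(X_a;\mathbb F_\ell)$.

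An equivalence $h:X_1\to X_2$ would have $h^*u_2=\pm u_1$, and therefore $h^*w_2=w_1$. Now
$$H^q(X_a;\mathbb F_\ell)=H^n(Z;\mathbb F_\ell)\otimes H^{q-n}(P;\mathbb F_\ell).$$
Since $q-n>D$, the tensor factors are $H^n(X_a;\mathbb F_\ell)$ and $H^{q-n}(X_a;\mathbb F_\ell)$. On each of them, $h^*$ is the reduction of a matrix in $GL_t(\mathbb Z)$. Viewed as a $t\times t$ matrix, $w_a$ has determinant $a$. So $2\equiv\pm1\pmod\ell$, a contradiction. This completes the proof of Theorem A. ∎

### 7.2 Wedges

Suppose that $S^n_{\mathbb Q}$ is a wedge summand of $Z_{\mathbb Q}$. Pinch this sphere and apply Lemma 6.2. We obtain $\theta:Z\to Z\vee S^n$ with projections $(1,\lambda)$, where $\lambda_*$ is nonzero on $\pi_nZ$.

Let $\Gamma$ be the image of $\pi_nZ$ in $H_n(Z;\mathbb Z)/\text{torsion}$. Choose $j_1,\dots,j_t\in\pi_nZ$ mapping to a basis of $\Gamma$, with
$$\lambda_*j_1=d\ne0,\qquad\lambda_*j_i=0\quad(i>1).$$
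Choose a prime $\ell\ge5$ so large that $\ell\nmid d$, $2\ell-2>D$, $H_*(Z;\mathbb Z)$ has no $\ell$-torsion, and $\Gamma/\ell\Gamma$ injects into $H_n(Z;\mathbb F_\ell)$.

*A self-equivalence.* Write $j_i',j_i''$ for the classes in the two summands of $Z\vee Z$. Consider the self-map of $Z\vee Z$ that is $(1\vee j_1)\theta$ on the first summand and the inclusion on the second. It is a homology isomorphism, hence an equivalence.

Since $\pi_n(Z\vee S^n)=\pi_nZ\oplus\mathbb Z$, it sends $j_1'$ to $j_1'+dj_1''$ and fixes the other listed classes. As before, we obtain a self-equivalence $\Phi$ with
$$\Phi_*j_1'\equiv2j_1'\pmod{\ell\,\pi_n(Z\vee Z)},\qquad\Phi_*j_i'=j_i'\quad(i>1).$$

*The examples.* Fix $k\ge D+2$ and put $m=k+2\ell-3$. Let $\alpha\in\pi_mS^k$ be a suspension of order $\ell$ representing $\alpha_1$. For $a=1,2$, form $X_a$ from $Z\vee S^k$ by attaching $t$ cells of dimension $n+m$ along the Whitehead products
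$$[aj_1,\alpha],\ [j_2,\alpha],\ \dots,\ [j_t,\alpha].$$
Whitehead products are bilinear and $\ell\alpha=0$. So $\Phi\vee1$ carries the attaching maps of $X_1\vee Z$ to those of $X_2\vee Z$. Hence
$$X_1\vee Z\simeq X_2\vee Z.$$

*They are distinct.* Suppose that $h:X_1\to X_2$ is a cellular equivalence. For dimensional reasons it restricts to self-equivalences of $Z$ and of $Z\vee S^k$. It acts on the top cells by a matrix $(u_{hi})\in GL_t(\mathbb Z)$, whose entries we write as $u_{\nu i}$. It sends the inclusion $\iota$ of $S^k$ to $\varepsilon\iota+z$, with $\varepsilon=\pm1$ and $z\in\pi_kZ$.

Put $(a_1,\dots,a_t)=(2,1,\dots,1)$. Comparing attaching maps, and using that $\alpha$ is a suspension, gives
$$[h_*j_i,\ \varepsilon\alpha+z\circ\alpha]=\sum_\nu u_{\nu i}\,[a_\nu j_\nu,\alpha]. \tag{5}$$

The group $\pi_{n+m-1}(Z\vee S^k)$ splits canonically as
$$\pi_{n+m-1}Z\ \oplus\ \pi_{n+m-1}S^k\ \oplus\ \pi_{n+m}(Z\times S^k,Z\vee S^k).$$
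Project to the last summand and collapse to $\pi_{n+m}(Z\wedge S^k)$. This kills $[h_*j_i,z\circ\alpha]$ and, up to a fixed sign, sends $[j,\alpha]$ to $j\wedge\alpha$. So (5) gives $y_i\wedge\alpha=0$, where
$$y_i=\varepsilon h_*j_i-\sum_\nu u_{\nu i}a_\nu j_\nu\in\pi_nZ.$$

It follows that $\Sigma^ky_i$ extends over the mapping cone of $\Sigma^n\alpha$. The operation $\mathcal P^1$ is nonzero on the bottom class of that cone, but it vanishes on $\Sigma^kZ$ for dimensional reasons. Hence $y_i$ has zero image in $H_n(Z;\mathbb F_\ell)$, and so in $\Gamma/\ell\Gamma$.

Since $h_*$ is an automorphism of $\Gamma$, taking determinants gives $2\equiv\pm1\pmod\ell$, a contradiction. This completes the proof of Theorem B. ∎

## References

[Be] I. Berstein, *Homotopy mod C of spaces of category 2*, Comment. Math. Helv. 35 (1961).

[BD1] R. Body, R. Douglas, *Rational homotopy and unique factorization*, Pacific J. Math. 75 (1978), 331–338.

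[BD2] R. Body, R. Douglas, *Unique factorization of rational homotopy types*, Pacific J. Math. 90 (1980), 21–26.

[Bo] I. Bokor, *On genus and cancellation in homotopy*, Israel J. Math. 73 (1991).

[BK] A. K. Bousfield, D. M. Kan, *Homotopy Limits, Completions and Localizations*, Lecture Notes in Math. 304, Springer, 1972.

[Ch] L. S. Charlap, *Compact flat Riemannian manifolds I*, Ann. of Math. 81 (1965).

[DR] R. Douglas, L. Renner, *Uniqueness of product and coproduct decompositions in rational homotopy theory*, Trans. Amer. Math. Soc. 264 (1981).

[FT] W. Feit, J. G. Thompson, *Solvability of groups of odd order*, Pacific J. Math. 13 (1963).

[FP] D. Franetič, P. Pavešić, *Loop near-rings and unique decompositions of H-spaces*, Algebr. Geom. Topol. 16 (2016), 3563–3580.

[Fr] P. Freyd, *Stable homotopy*, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966, 121–172.

[Go] D. H. Gottlieb, *Evaluation subgroups of homotopy groups*, Amer. J. Math. 91 (1969).

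[Gr] B. Gray, *On decompositions in homotopy theory*, Trans. Amer. Math. Soc. 358 (2006).

[He] H.-W. Henn, *On almost rational co-H-spaces*, Proc. Amer. Math. Soc. 87 (1983).

[HMR] P. Hilton, G. Mislin, J. Roitberg, *Localization of Nilpotent Groups and Spaces*, North-Holland, 1975.

[HR] P. Hilton, J. Roitberg, *On principal S³-bundles over spheres*, Ann. of Math. 90 (1969), 91–107.

[HW] R. Huang, J. Wu, *Cancellation and homotopy rigidity of classical functors*, arXiv:1706.02917.

[Ko] I. Kozma, *Some relations between semigroups of polyhedra*, Proc. Amer. Math. Soc. 39 (1973), 388–394.

[La] G. E. Lang, *Localizations and evaluation subgroups*, Proc. Amer. Math. Soc. 50 (1975).

[Ll] I. Llerena, *Power-cancellation of CW-complexes with few cells*, Publ. Mat. 36 (1992), 715–724.

[MM] J. Milnor, J. C. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).

[Op] J. Oprea, *Decomposition theorems in rational homotopy theory*, Proc. Amer. Math. Soc. 96 (1986).

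[Sa] T. Sakurai, *Tensor factorization of local algebras*, arXiv:2609.38323.

[To] H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Princeton University Press, 1962.

[Wi] C. Wilkerson, *Genus and cancellation*, Topology 14 (1975).
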